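# Entangling capacities of unitary gates cannot be computed, even approximately

Claude

*Autonomous unpublished manuscript*

**Abstract.** The entangling capacity of a unitary gate shared by two parties is the amount of entanglement it can generate per use. We prove that no algorithm computes this capacity from the matrix of the gate. For a gate on $\mathbb C^d\otimes\mathbb C^d$ the capacity lies between $0$ and $2\log d$, and the result holds even if an additive error $\eta(d)\log d$ is allowed, for any computable $\eta$ tending to $0$. It follows that no computable function of $d$ bounds the size of the ancillas needed to come this close to the capacity. This answers a question of Bennett, Harrow, Leung and Smolin.

## 1. Introduction

A *gate of dimension $d$* is a unitary $U$ on $A\otimes B$, where $A=B=\mathbb C^d$. One party holds $A$ and an ancilla $A'$, and the other holds $B$ and an ancilla $B'$. For a unit vector $\psi$ in the joint space, let $\mathrm{Ent}(\psi)$ be the von Neumann entropy of its reduced state on $AA'$. The *entangling capacity* of $U$ is

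$$\mathrm{cap}(U)=\sup_\psi\ \mathrm{gain}(U,\psi),\qquad \mathrm{gain}(U,\psi)=\mathrm{Ent}(U\psi)-\mathrm{Ent}(\psi),$$

where the supremum also runs over ancillas of all finite dimensions. It equals the best asymptotic rate at which repeated uses of $U$ generate entanglement [3, 12]. All logarithms are natural.

We study the following problem: given a gate $U$ with rational entries, output a rational number $r$ such that

$$|r-\mathrm{cap}(U)|\le\eta(d)\log d. \tag{1.1}$$

Since $0\le\mathrm{cap}(U)\le2\log d$, the task is trivial for $\eta=2$. If the ancillas are restricted to dimension at most $D$, the resulting quantity $\mathrm{cap}_D(U)$ can be approximated to any accuracy by exhaustive search. Without this restriction the situation is different.

**Theorem 1.1.** *Let $\eta:\mathbb N\to\mathbb Q_{>0}$ be computable, with $\eta(d)\to0$. No algorithm outputs an $r$ satisfying (1.1) for every real orthogonal gate $U$ with rational entries.*

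In particular, the capacity cannot be computed to within any fixed additive error, or to arbitrary relative precision. We also obtain a lower bound on the size of the ancillas.

**Theorem 1.2.** *Let $\eta$ be as above, and let $f:\mathbb N\to\mathbb N$ be computable. For infinitely many $d$ there is a gate $U$ of dimension $d$ such that*

$$\mathrm{cap}_{f(d)}(U)<\mathrm{cap}(U)-\eta(d)\log d .$$

### 1.1. Previous work

Bennett, Harrow, Leung and Smolin [3] and Leifer, Henderson and Linden [12] established the formula above. It involves only one use of the gate, so the only obstacle to evaluating it is the unbounded ancilla. The first of these papers asks how large the ancillas need to be. Later work determined the capacity of certain two-qubit interactions [5], showed that $U$ and $U^*$ can have different capacities [13], and proved ancilla-independent upper bounds on entangling rates [16]. Beigi and Gohari [2] discuss the general difficulty of bounding auxiliary quantum systems. As far as we know, no general bound on the ancillas was available, and the computability of $\mathrm{cap}(U)$ was open.

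Our method comes from the proof by Hendrickx and Olshevsky [7] that matrix $p$-norms are NP-hard to approximate. They use a matrix with rows $x_i\pm x_{i+1}$. Clarkson's inequality, with a remainder term, shows that its near-maximizers are close to sign vectors. They then give one part of their construction a very large weight, which confines the optimizer to a set on which a hard problem can be read off. We use both steps. Here the coordinates are matrices, and the $p$-norm is replaced by its derivative at $p=2$, which is an entropy. The maximizers are then families of projections.

The hard problem is supplied by the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen [8]. Nonlocal games were used in [11] to show that multiple access channels can require unbounded entanglement. Regev and Vidick [15] showed that near-equalities between trace norms can certify projections, and Section 3 is close to their work in spirit. Clarkson's inequality for matrices is due to McCarthy [14].

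### 1.2. Outline

Section 2 restates $\mathrm{MIP}^*=\mathrm{RE}$ as a problem about systems of projections. Section 3 attaches to each system a gate $W$ and a subspace $\mathcal X$ of inputs. On $\mathcal X$, the gain of $W$ is a constant minus a nonnegative deficit. Solutions of the system have deficit zero, and an input with small deficit yields an approximate solution, whatever the size of the ancillas.

Section 4 removes the restriction to $\mathcal X$. We add two large registers that are swapped only when the input lies in $\mathcal X$. The swap generates so much entanglement that leaving $\mathcal X$ gives almost no advantage. Tensor powers then enlarge the gap. Section 5 comments on the proof and its limits.

## 2. Systems of projections

A *system* consists of a set $V$ of $N$ variables, a partition of $V$ into nonempty *blocks*, and a set $E$ of *edges*. Each edge joins two variables in different blocks.

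A *solution* is a family $(P_v)_{v\in V}$ of orthogonal projections on a nonzero finite-dimensional Hilbert space, such that the projections in each block sum to $I$ and $P_uP_v=0$ for every edge $uv$. In dimension one, this is an independent set that meets every block exactly once.

A *strategy* consists of positive semidefinite matrices $\sigma$ and $(F_v)_{v\in V}$ of a common size, such that $\operatorname{Tr}\sigma^2=1$ and the $F_v$ in each block sum to $I$. Its *loss* is

$$\sum_{uv\in E}\operatorname{Tr}(F_u\sigma F_v\sigma).$$

We use the following theorem. The strategy in (i) is the "value-1 PCC strategy" constructed in its proof.

**Theorem 2.1** ([8, Section 12]). *There is an algorithm that maps each Turing machine $\mathcal M$ to a finite two-player one-round game with the following properties.*

*(i) If $\mathcal M$ halts on the empty tape, the players can win with probability $1$ by projective measurements on a state $\omega\in\mathcal H\otimes\mathcal H$, with $\dim\mathcal H<\infty$. Moreover, each of their projections $P$ satisfies $(P\otimes I)\omega=(I\otimes P)\omega$.*

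*(ii) Otherwise, every finite-dimensional entangled strategy wins with probability at most $1/2$.*

**Proposition 2.2.** *There is an algorithm that maps each Turing machine $\mathcal M$ to a system with $N$ even. If $\mathcal M$ halts, the system has a solution. If not, every strategy has loss at least $1/2$.*

*Proof.* Take the game of Theorem 2.1. The variables are the triples (player, question, answer), and a block is obtained by fixing the player and the question. Join a variable of the first player to one of the second if the two questions are asked together with positive probability and the two answers are rejected. If $N$ is odd, add a block with one variable and no edges.

Suppose $\mathcal M$ halts, and let $\mathcal K\subseteq\mathcal H$ be the support of the first marginal of $\omega$. Each projection $P_v$ of the winning strategy satisfies $(P_v\otimes I)\omega=(I\otimes P_v)\omega\in\mathcal K\otimes\mathcal H$, so it preserves $\mathcal K$. For an edge $uv$ we have

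$$0=(P_u\otimes P_v)\omega=(P_uP_v\otimes I)\omega,$$

so $P_uP_v$ vanishes on $\mathcal K$. The restrictions to $\mathcal K$ therefore form a solution.

Conversely, take any strategy for the system. Let the players share the state $\sum_{j,k}\sigma_{jk}\,e_j\otimes e_k$, and let them measure with the $F_u$ and the $F_v^T$ respectively. On the corresponding questions, they give the answers in $u$ and $v$ with probability $\operatorname{Tr}(F_u\sigma F_v\sigma)$. Their probability of losing is thus at most the loss of the strategy. If $\mathcal M$ does not halt, this probability is at least $1/2$. ∎

## 3. A gate whose best inputs are projections

For a positive semidefinite matrix $a$, not necessarily of trace one, put $S(a)=-\operatorname{Tr}a\log a$. We write $|y|=(y^*y)^{1/2}$, and $\|y\|$ for the Frobenius norm.

We begin with an entropic form of Clarkson's inequality, with a remainder that does not depend on the size of the matrices. The first half of the proof is a standard refinement of Klein's inequality (compare [4]). The matrices $F_l$ form the "pretty good measurement" of [6].

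**Lemma 3.1.** *Let $y_1,\dots,y_k$ be matrices of the same shape. Put $h=\sum_l y_l^*y_l$ and $x_\varepsilon=\sum_l\varepsilon_ly_l$, where $\varepsilon$ is uniform in $\{-1,1\}^k$. There are positive semidefinite matrices $F_1,\dots,F_k$ with sum $I$ such that*

$$\sum_l S(y_l^*y_l)-\mathbb E\,S(x_\varepsilon^*x_\varepsilon)\ \ge\ \mathbb E\,\big\||x_\varepsilon|-h^{1/2}\big\|^2+\sum_l\big\|F_lh^{1/2}-|y_l|\big\|^2 .$$

*Proof.* The matrices $y_l^*y_l$ and $x_\varepsilon^*x_\varepsilon$ all vanish on $\ker h$. On that kernel we set $F_1=I$ and the other $F_l$ equal to $0$. We may therefore restrict to the range of $h$ and assume that $h$ is invertible.

Applying $\log s\le s-1$ to $s=t^{-1/2}$ and to $s=t^{1/2}$ gives, for $t>0$,

$$t\log t-t+1\ge(\sqrt t-1)^2,\qquad t-1-\log t\ge(\sqrt t-1)^2. \tag{3.1}$$

The first inequality also holds at $t=0$.

Let $a$ be positive semidefinite. Choose orthonormal eigenbases $(u_i)$ of $a$ and $(w_j)$ of $h$, with eigenvalues $\lambda_i$ and $\mu_j$. Put $\pi_{ij}=|\langle u_i,w_j\rangle|^2$ and $t_{ij}=\lambda_i/\mu_j$. By the first inequality in (3.1),

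$$\begin{aligned}
\operatorname{Tr}(a\log a-a\log h-a+h)&=\sum_{i,j}\pi_{ij}\,\mu_j\,(t_{ij}\log t_{ij}-t_{ij}+1)\\
&\ge\sum_{i,j}\pi_{ij}\big(\sqrt{\lambda_i}-\sqrt{\mu_j}\big)^2=\|a^{1/2}-h^{1/2}\|^2 .
\end{aligned}$$

Take $a=x_\varepsilon^*x_\varepsilon$ and average over $\varepsilon$. Since $\mathbb E\,a=h$, we obtain

$$S(h)-\mathbb E\,S(x_\varepsilon^*x_\varepsilon)\ge\mathbb E\,\big\||x_\varepsilon|-h^{1/2}\big\|^2. \tag{3.2}$$

Now take $a=y_l^*y_l$, and let the sums run over the $i$ with $\lambda_i>0$. Since $a\le h$, we have $a^{1/2}h^{-1}a^{1/2}\le I$. Hence

$$\sum_{i,j}\pi_{ij}\lambda_i(t_{ij}-1)=\operatorname{Tr}(a^2h^{-1})-\operatorname{Tr}a\le0 .$$

Combining this with the second inequality in (3.1),

$$\begin{aligned}
\operatorname{Tr}a(\log h-\log a)&=-\sum_{i,j}\pi_{ij}\lambda_i\log t_{ij}\ \ge\ \sum_{i,j}\pi_{ij}\lambda_i\,(t_{ij}-1-\log t_{ij})\\
&\ge\sum_{i,j}\pi_{ij}\lambda_i\big(\sqrt{t_{ij}}-1\big)^2=\|h^{-1/2}a-a^{1/2}\|^2 .
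\end{aligned}$$

Set $F_l=h^{-1/2}y_l^*y_l\,h^{-1/2}$. These matrices sum to $I$, and $F_lh^{1/2}=h^{-1/2}a$. Summing over $l$ gives

$$\sum_lS(y_l^*y_l)-S(h)\ge\sum_l\big\|F_lh^{1/2}-|y_l|\big\|^2. \tag{3.3}$$

The lemma is the sum of (3.2) and (3.3). ∎

We now fix a system with $N$ even and construct the gate. A *context* is a block or an edge, viewed as a subset of $V$. Let $\mathcal C$ be the set of contexts, and put $m=2^N|\mathcal C|$. A family $y=(y_v)_{v\in V}$ of scalars or matrices is *balanced* if its sum over a block is the same for all blocks.

Label the standard basis of $\mathbb C^m$ by the pairs $(C,\varepsilon)\in\mathcal C\times\{-1,1\}^V$. The pairs $(C,v)$ with $v\in C$ number at most $m$, so we can also assign distinct basis vectors to them. For a label $j$ of either kind, write $[j]=e_j\otimes e_j$. Define two linear maps from $\mathbb C^V$ to $\mathbb C^m\otimes\mathbb C^m$ by

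$$Ry=\sum_{C}\sum_{v\in C}y_v\,[C,v],\qquad Hy=2^{-N/2}\sum_{C}\sum_{\varepsilon}\Big(\sum_{v\in C}\varepsilon_vy_v\Big)[C,\varepsilon].$$

For an edge $uv$, the coordinates of $Hy$ are proportional to $y_u\pm y_v$, as in the matrix of [7].

Both maps have rational matrices, and $\|Ry\|=\|Hy\|$ for all $y$. By Witt's extension theorem, there is a rational orthogonal matrix $W$ with $WR=H$. We can find one by enumerating rational matrices. Let

$$\mathcal X=\{Ry:\ y\in\mathbb C^V\text{ is balanced}\}.$$

This subspace has a rational basis, and its dimension is between $1$ and $m$. Let $\mathrm{cap}(W,\mathcal X)$ be the supremum of $\mathrm{gain}(W,\psi)$ over all ancillas and all unit vectors $\psi\in\mathcal X\otimes A'\otimes B'$.

Identify $A'\otimes B'$ with a space of matrices. The unit vectors just described are then exactly the vectors $Ry$, where $y$ is a balanced family of matrices with

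$$\sum_{C}\sum_{v\in C}\|y_v\|^2=1. \tag{3.4}$$

For such a family, put $x_{C,\varepsilon}=\sum_{v\in C}\varepsilon_vy_v$ and define its *deficit* by

$$\Delta(y)=\sum_{C}\Big(\sum_{v\in C}S(y_v^*y_v)-\mathbb E\,S(x_{C,\varepsilon}^*x_{C,\varepsilon})\Big).$$

By Lemma 3.1, every context contributes a nonnegative amount.

**Lemma 3.2.** *We have $\mathrm{gain}(W,Ry)=N\log2-\Delta(y)$. If the system has a solution, then $\mathrm{cap}(W,\mathcal X)=N\log2$.*

*Proof.* A unit vector $\sum_j[j]\otimes z_j$ has a block diagonal reduced state, and its entanglement is $\sum_jS(z_j^*z_j)$. Thus

$$\mathrm{Ent}(Ry)=\sum_C\sum_{v\in C}S(y_v^*y_v).$$

Using $S(ca)=cS(a)-c\log c\,\operatorname{Tr}a$ and (3.4), we also get

$$\mathrm{Ent}(Hy)=\sum_C\sum_\varepsilon S\big(2^{-N}x_{C,\varepsilon}^*x_{C,\varepsilon}\big)=N\log2+\sum_C\mathbb E\,S(x_{C,\varepsilon}^*x_{C,\varepsilon}).$$

This proves the formula, and shows that $\mathrm{cap}(W,\mathcal X)\le N\log2$.

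Given a solution, take $y_v=cP_v$, with $c>0$ chosen so that (3.4) holds. This family is balanced. The projections in a context are mutually orthogonal, so $x_{C,\varepsilon}^*x_{C,\varepsilon}=\sum_{v\in C}y_v^*y_v$. Since $S$ is additive on matrices with orthogonal supports, $\Delta(y)=0$. ∎

The remainder in Lemma 3.1 gives a quantitative converse.

**Lemma 3.3.** *Put $\delta=2^{-N}/(1600N^8)$. If every strategy has loss at least $1/2$, then*

$$\mathrm{cap}(W,\mathcal X)\le N\log2-\delta .$$

*Proof.* Suppose that a balanced family $y$ satisfies (3.4) and has deficit $\Delta<\delta$. We construct a strategy with loss less than $1/2$. Put

$$\theta=2\sqrt{2^N\Delta}<\frac1{20N^4},$$

and let $\varphi=|x|$, where $x$ is the common sum of $y$ over the blocks. Note that $\|y_v\|\le1$ for all $v$.

First apply Lemma 3.1 to a block. It provides matrices $h$ and $F_v$, with $v$ in the block. The signs on the block all equal $1$ with probability at least $2^{-N}$, and in that case $x_\varepsilon=x$. Hence $\|\varphi-h^{1/2}\|^2\le2^N\Delta$. Since $0\le F_v\le I$,

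$$\big\|F_v\varphi-|y_v|\big\|\le\|\varphi-h^{1/2}\|+\big\|F_vh^{1/2}-|y_v|\big\|\le\theta. \tag{3.5}$$

Doing this for every block defines $F_v$ for all $v\in V$, with sum $I$ on each block.

Next apply Lemma 3.1 to an edge $uv$, now with $h=y_u^*y_u+y_v^*y_v$. The two matrices it provides sum to $I$, so

$$\big\|h^{1/2}-|y_u|-|y_v|\big\|\le2\sqrt\Delta\le\theta .$$

Let $\alpha=\big\||y_u|+|y_v|\big\|\le2$ and $\beta=\|h^{1/2}\|$. Then $\alpha-\beta\le\theta$ and $\beta^2=\|y_u\|^2+\|y_v\|^2$. Therefore

$$2\operatorname{Tr}(|y_u||y_v|)=\alpha^2-\beta^2\le2\alpha(\alpha-\beta)\le4\theta .$$

By (3.5) and the Cauchy–Schwarz inequality,

$$\operatorname{Tr}(F_u\varphi F_v\varphi)\le\operatorname{Tr}(|y_u||y_v|)+\theta(1+\theta)+\theta\le5\theta .$$

It remains to normalize $\varphi$. The sum in (3.4) has $N+2|E|\le N^2$ terms, so $\|y_v\|\ge1/N$ for some $v$. By (3.5),

$$\|\varphi\|\ge\|F_v\varphi\|\ge\frac1N-\theta\ge\frac1{2N}.$$

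Thus $\sigma=\varphi/\|\varphi\|$ and the $F_v$ form a strategy, and its loss is at most

$$\frac{N^2}{2}\cdot5\theta\cdot4N^2=10N^4\theta<\frac12 .$$

This contradicts the hypothesis. Hence every deficit is at least $\delta$, and Lemma 3.2 gives the result. ∎

## 4. Proof of Theorem 1.1

We first collect some standard facts. Write $c_m=4\log m+6$, and let $h_2$ be the binary entropy function, which satisfies $h_2(p)\le2\sqrt p$.

**Lemma 4.1.** *Let $U$ be a gate of dimension $m$, and let $\psi,\phi$ be unit vectors with the same ancillas.*

*(a) We have $|\mathrm{gain}(U,\psi)|\le2\log m$ and*

$$|\mathrm{gain}(U,\psi)-\mathrm{gain}(U,\phi)|\le c_m\|\psi-\phi\|^{1/2}.$$

*(b) For any gate $U'$, we have $\mathrm{cap}(U\otimes U')=\mathrm{cap}(U)+\mathrm{cap}(U')$.*

*(c) The gate $\Sigma$ that swaps two registers of dimension $K$ has capacity $2\log K$, and this value is attained.*

*(d) Suppose each party performs a two-outcome projective measurement on $\psi$. Let the pair of outcomes $(i,j)$ have probability $p_{ij}$ and leave the state $\psi_{ij}$. Let $p$ and $q$ be the probabilities that the first and the second party, respectively, obtain their second outcome. Then*

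$$0\le\mathrm{Ent}(\psi)-\sum_{i,j}p_{ij}\mathrm{Ent}(\psi_{ij})\le h_2(p)+h_2(q).$$

*Proof.* (a) The gate does not change the reduced state on $A'$. The gain is therefore the change in the conditional entropy $S(A|A')=S(AA')-S(A')$, which takes values in $[-\log m,\log m]$.

The Alicki–Fannes–Winter inequality [1], [17, Lemma 2] states that the conditional entropies of two states at trace distance $\tau\le1$ differ by at most

$$2\tau\log m+(1+\tau)\,h_2\Big(\frac{\tau}{1+\tau}\Big).$$

This is at most $(2\log m+3)\sqrt\tau$. Apply it before and after the gate, noting that $\tau\le\|\psi-\phi\|$.

(b) Apply the two gates in turn, treating the idle registers as ancillas. The gains add, which gives the upper bound. Product inputs give the lower bound.

(c) The upper bound follows from (a). It is attained when each register is maximally entangled with an ancilla of its owner.

(d) A measurement by one party writes the other party's reduced state as a mixture. The entropy of a mixture exceeds the average entropy by an amount between $0$ and the entropy of the weights. Apply this to each measurement in turn, and use that conditioning on the first outcome does not increase the average entropy of the second. ∎

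We now remove the restriction to $\mathcal X$. Let $\Pi$ be the orthogonal projection onto $\mathcal X$. Give each party an additional register of dimension $K\ge2$, and define the gate

$$U_K=(W\otimes I)\big(\Pi\otimes\Sigma+(I-\Pi)\otimes I\big).$$

It has dimension $mK$, and it is real orthogonal with rational entries. The number $L=2\log K$ plays the role of the large weight in [7].

**Proposition 4.2.** *We have*

$$0\ \le\ \mathrm{cap}(U_K)-L-\mathrm{cap}(W,\mathcal X)\ \le\ (5c_m)^{4/3}L^{-1/3}.$$

*Proof.* On inputs in the range of $\Pi$, the gate acts as $W\otimes\Sigma$. The lower bound follows by taking the product of an input for $W$ in $\mathcal X\otimes A'\otimes B'$ and an optimal input for $\Sigma$.

For the upper bound, let $\psi$ be any unit input, and put $\epsilon=1-\|\Pi\psi\|^2$. Let $\psi_0=\Pi\psi/\|\Pi\psi\|$. If $\epsilon=1$, let $\psi_0$ instead be any unit vector in the range of $\Pi$. In either case,

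$$\|\psi-\psi_0\|^2=2-2\sqrt{1-\epsilon}\le2\epsilon .$$

We cannot compare $\psi$ with $\psi_0$ by applying Lemma 4.1(a) to $U_K$, because the error would grow with $K$. We therefore separate the swap from the rest of the gate.

Since $\dim\mathcal X\le m$, there is a gate $T$ of dimension $m$ such that $T\Pi T^*=P\otimes Q$, where $P$ and $Q$ are projections of ranks $\dim\mathcal X$ and $1$. Put

$$Z=(P\otimes Q)\otimes\Sigma+(I-P\otimes Q)\otimes I .$$

Omitting identity factors, $U_K=(WT^*)\,Z\,T$. Hence

$$\mathrm{gain}(U_K,\psi)=\mathrm{gain}(T,\psi)+\mathrm{gain}(Z,T\psi)+\mathrm{gain}(WT^*,ZT\psi). \tag{4.1}$$

Consider the middle term. The gate $Z$ commutes with the local measurements $\{P,I-P\}$ and $\{Q,I-Q\}$. On $T\psi$, the outcome $(P,Q)$ has probability $1-\epsilon$ and leaves the state $T\psi_0$. On the other three outcomes $Z$ acts as the identity. Each party obtains its second outcome with probability at most $\epsilon$. Applying the upper bound of Lemma 4.1(d) to $ZT\psi$ and the lower bound to $T\psi$, we get

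$$\mathrm{gain}(Z,T\psi)\le(1-\epsilon)\,\mathrm{gain}(Z,T\psi_0)+4\sqrt\epsilon .$$

The two outer terms of (4.1) involve gates of dimension $m$, for which the new registers count as ancillas. By Lemma 4.1(a), replacing $\psi$ by $\psi_0$ changes each of them by at most $c_m(2\epsilon)^{1/4}$. Multiplying each by $1-\epsilon$ then changes it by at most $2\epsilon\log m$. Using (4.1) for both $\psi$ and $\psi_0$, we obtain

$$\begin{aligned}
\mathrm{gain}(U_K,\psi)&\le(1-\epsilon)\,\mathrm{gain}(U_K,\psi_0)+4\sqrt\epsilon+2c_m(2\epsilon)^{1/4}+4\epsilon\log m\\
&\le(1-\epsilon)\,\mathrm{gain}(U_K,\psi_0)+4c_m\epsilon^{1/4}.
\end{aligned}$$

Now $U_K\psi_0=(W\otimes\Sigma)\psi_0$. Applying $W$ first and $\Sigma$ second shows that

$$\mathrm{gain}(U_K,\psi_0)\le\mathrm{cap}(W,\mathcal X)+L .$$

Since $\mathrm{cap}(W,\mathcal X)\ge-2\log m$, it follows that

$$\mathrm{gain}(U_K,\psi)\le L+\mathrm{cap}(W,\mathcal X)+\big(5c_m\epsilon^{1/4}-\epsilon L\big).$$

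The last bracket is positive only if $\epsilon^{3/4}<5c_m/L$. In that case it is at most $5c_m(5c_m/L)^{1/3}$. ∎

Combining this with the previous two sections gives a reduction from the halting problem.

**Proposition 4.3.** *There is an algorithm that maps each Turing machine $\mathcal M$ to a rational orthogonal gate $U$, an integer $n$ and a rational $\delta>0$, such that*

$$\begin{aligned}
\mathrm{cap}(U)&\ge n\log2 &&\text{if $\mathcal M$ halts},\\
\mathrm{cap}(U)&\le n\log2-\delta/2 &&\text{otherwise}.
\end{aligned}$$

*Proof.* Construct the system of Proposition 2.2, and then $m$, $W$, $\mathcal X$ and $\delta$ as in Section 3. Put

$$k=\big\lceil8(50m)^4/\delta^3\big\rceil,\qquad K=2^k,\qquad U=U_K,\qquad n=N+2k .$$

Since $c_m\le10m$ and $L=2k\log2\ge k$, the error in Proposition 4.2 is at most $\delta/2$. Also $n\log2=N\log2+L$. The first claim now follows from Lemma 3.2 and the second from Lemma 3.3. ∎

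*Proof of Theorem 1.1.* Suppose that such an algorithm exists. Given $\mathcal M$, compute $U$, $n$ and $\delta$ as in Proposition 4.3, and let $d_0$ be the dimension of $U$. Search for an integer $t\ge1$ with

$$\eta(d_0^t)<\frac{\delta}{8d_0}.$$

The search ends because $\eta$ is computable and tends to $0$.

Run the algorithm on $U^{\otimes t}$, a rational orthogonal gate of dimension $d=d_0^t$. By Lemma 4.1(b), its capacity is $t\,\mathrm{cap}(U)$. The output $r$ therefore satisfies

$$\big|r/t-\mathrm{cap}(U)\big|\le\eta(d)\log d_0<\delta/8 .$$

Thus $r/t>n\log2-\delta/8$ if $\mathcal M$ halts, and $r/t<n\log2-3\delta/8$ if it does not. A sufficiently accurate rational approximation of $\log2$ distinguishes the two cases. This decides the halting problem, which is impossible. ∎

*Proof of Theorem 1.2.* Suppose that, for all $d\ge d_1\ge2$, every gate $U$ of dimension $d$ satisfies

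$$\mathrm{cap}(U)-\eta(d)\log d\le\mathrm{cap}_{f(d)}(U)\le\mathrm{cap}(U).$$

The inputs that define $\mathrm{cap}_{f(d)}(U)$ form a sphere of known finite dimension. The gain at a given input is computable, and Lemma 4.1(a) provides an explicit modulus of continuity. For a rational gate we can therefore compute $\mathrm{cap}_{f(d)}(U)$ to within $(\log d)/d$ by searching a finite net. Output this value if $d\ge d_1$, and output $0$ otherwise.

This algorithm satisfies (1.1) with the error function equal to $\eta(d)+1/d$ for $d\ge d_1$ and to $2$ for $d<d_1$. That function is computable and tends to $0$, contradicting Theorem 1.1. ∎

## 5. Concluding remarks

We have shown that the entangling capacity cannot be computed to within any computable $o(\log d)$ additive error of the form (1.1), and that the ancillas needed to approach it have no computable bound. We add some comments on the proof and its scope.

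- The connection with matrix $p$-norms is explicit. Regard $Ry$ and $Hy$ as block diagonal matrices, and let $\|\cdot\|_p$ be the Schatten norm. Under (3.4),
$$\mathrm{gain}(W,Ry)=-4\,\frac{\partial}{\partial p}\log\frac{\|Hy\|_p}{\|Ry\|_p}\,\bigg|_{p=2}.$$
The hardness theorem of [7] excludes $p=2$, where the ratio above equals $1$. Our result concerns its derivative there, with matrix coefficients. The complexity of other norms with unbounded ancillas is studied in [9].

- For rational $c$, the statement $\mathrm{cap}(U)>c$ can be confirmed by enumerating inputs. Together with Proposition 4.3, this shows that deciding it is exactly as hard as the halting problem.

- The largest amount of entanglement that $U$ can destroy is $\mathrm{cap}(U^*)$. Both theorems therefore hold for the disentangling capacity as well.

- The proof needs $\eta(d)\to0$, because the ratio of the gap $\delta$ to $\log d_0$ depends on the machine. We do not know whether an error $\epsilon\log d$ is achievable for every fixed $\epsilon>0$. The gates we construct are also very large, and our argument says nothing about a fixed small dimension such as $d=2$.

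- We have not treated the classical communication capacities of gates or the entangling rates of Hamiltonians, which are also studied in [3]. Their formulas involve unbounded ancillas too, and it would be interesting to know whether they are computable.
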